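\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bbR{\mathbb R}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbC{\mathbb C}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\fn{\mathfrak n}
\newcommand\fp{\mathfrak p}
\newcommand\sG{\mathsf G}
\newcommand\bv{\mathsf b}
\newcommand\bX{\overline X}
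\newcommand\tZ{\widetilde Z}
\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Str{Str}
\DeclareMathOperator\str{str}
\DeclareMathOperator\erf{erf}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Gram{Gram}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\dom{dom}
\DeclareMathOperator\sign{sign}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\End{End}
\DeclareMathOperator\SL{SL}

\begin{document}

\title[Torsion of manifolds with cusps of rank one]{Analytic and Reidemeister torsion of locally symmetric manifolds with cusps of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the regularized analytic torsion of a locally symmetric manifold with cusps of rank one through the Reidemeister torsion of its Borel--Serre compactification. The formula holds for every cusped hyperbolic manifold of finite volume, and for every neat arithmetic quotient associated with a $\bbQ$-simple group of $\bbQ$-rank one. The coefficients come from any finite dimensional representation of the group, twisted by any unitary representation of the lattice. In particular, the continuous spectrum may reach zero.
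\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a flat Hermitian vector bundle over a closed Riemannian manifold $Y$. Ray and Singer \cite{RS} defined its analytic torsion by
\[
\log T(Y;E)=\frac12\sum_q(-1)^qq\,\zeta_q'(0),
\]
where $\zeta_q$ is the zeta function of the Hodge Laplacian in degree $q$. By the theorem of Cheeger \cite{Ch} and M\"uller \cite{Mu1}, as extended in \cite{Mu2,BZ}, it equals the Reidemeister torsion whenever the induced metric on $\det E$ is flat. Following Bergeron and Venkatesh \cite{BV}, this equality is used to turn spectral estimates into estimates for the torsion in the cohomology of cocompact arithmetic groups. For groups that are not cocompact there is a regularized analytic torsion \cite{MP,MzM}, but its relation with Reidemeister torsion is known only in special cases.

Albin, Rochon and Sher \cite{ARS1,ARS2} and Vertman \cite{Ve} treated manifolds with cusps or fibred cusps under acyclicity or Witt conditions at infinity. For hyperbolic $3$-manifolds, Calegari and Venkatesh \cite{CV} compared the torsions of pairs of manifolds with matching cusps, and Raimbault \cite{Ra} proved an asymptotic equality along sequences. Pfaff \cite{Pf} obtained an exact formula in all odd dimensions, in which the analytic torsion of the cusps remains as a term.

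The closest results are due to M\"uller and Rochon. In \cite[Theorem~1.1]{MR1} they gave a formula with an explicit defect for oriented hyperbolic manifolds of odd dimension. It requires the cusp cross-sections to be tori, and the representation $\varrho$ defining the coefficients to satisfy $\varrho\not\cong\varrho\circ\vartheta$, where $\vartheta$ is the Cartan involution. The second condition keeps the spectrum away from zero, and it excludes the trivial representation. In \cite{MR2} they considered torsion free subgroups of finite index in $\SL(2,\mathcal O_F)$, for number fields with $r_2$ odd and $r_1+r_2>2$ and with a restriction on the coefficients if $r_1=0$. They left the case $r_1=r_2=1$ open. See \cite{Be} for a recent account of these two theorems and their applications.

In this paper we remove both hypotheses of \cite{MR1} and extend the formula to $\bbQ$-rank one. Let $G$ be a semisimple Lie group with finite centre and finitely many components, and let $K$ be a maximal compact subgroup. Give $G/K$ the metric induced by a multiple of the Killing form. Let $\Gamma\subset G$ be a torsion free lattice which is not cocompact, and put $X=\Gamma\backslash G/K$ and $d=\dim X$. We consider two cases:
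\begin{itemize}
\item[(A)] the Lie algebra of $G$ is simple of real rank one;
\item[(B)] $G=\mathbf G(\bbR)$ for a connected $\bbQ$-simple group $\mathbf G$ of $\bbQ$-rank one, and $\Gamma$ is a neat arithmetic subgroup.
\end{itemize}
Let $\varrho$ be a finite dimensional complex representation of $G$ and $\sigma$ a finite dimensional unitary representation of $\Gamma$. Let $E\to X$ be the flat bundle of $\varrho|_\Gamma\otimes\sigma$, with the metric of Matsushima and Murakami \cite{MM}.

The manifold $X$ is the interior of a compact manifold $\bX$ with boundary $Z$. On each end we fix a Busemann function $r$ tending to $+\infty$. Let $\theta_X(t)$ be the constant term, as $\ell\to\infty$, of
\[
\sum_q(-1)^qq\int_{\{r\le\ell\}}\tr e^{-t\Delta_q}(x,x)\,dx .
\]
As in \cite{MP,ARS1}, the analytic torsion is defined by
\begin{equation}\label{int.1}
\log T(X;E)=\tfrac12\cI(\theta_X),\qquad
\cI(g)=\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\Big(\int_0^1g(t)\,t^{s}\frac{dt}t+\int_1^\infty g(t)\,t^{s}\frac{dt}t\Big),
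\end{equation}
where the two integrals are continued separately to $s=0$.

The other ingredients are defined in \S\ref{cb.0}, and we only summarize them here. The forms on $Z$ that are invariant under the unipotent radicals make up a complex $\cV$. It is graded by a real \emph{weight} $a$: a form of weight $a$ has norm proportional to $e^{-ar}$ on the cross-section at height $r$. We write $\cH^q_a$ for the harmonic elements of degree $q$ and weight $a$. We put $\theta_a(t)=\sum(-1)^qq\,e^{-tb^2}$, where the sum runs over the nonzero eigenvalues $b^2$ of the Laplacian of $\cV$ in weight $a$ and $q$ is the degree. The basis $\mu_Z$ of $H^*(Z;E)$ is orthonormal. The basis $\mu_X$ of $H^*(\bX;E)$ consists of classes of orthonormal $L^2$-harmonic forms, completed by classes with orthonormal boundary values. Finally, $\pa_q$ is the connecting map from the classes of negative weight in $H^q(Z;E)$ to the $L^2$-harmonic forms of degree $q+1$, and $\det'\pa_q$ is the product of its nonzero singular values.

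\begin{theorem}\label{int.2}
In cases \textup{(A)} and \textup{(B)}, and for all $\varrho$ and $\sigma$, the analytic torsion is well defined and
\begin{equation}\label{int.3}
\log T(X;E)=\log\tau(\bX,E,\mu_X)-\frac12\log\tau(Z,E,\mu_Z)-\sum_q(-1)^q\log{\det}'\pa_q+\alpha+\beta ,
\end{equation}
where $\tau$ denotes Reidemeister torsion and
\begin{align*}
\alpha&=\frac14\sum_q(-1)^q\Big((2q+1)\sum_{a\ne0}\sign(a)\log(2|a|)\dim\cH^q_a-\log2\cdot\dim\cH^q_0\Big),\\
\beta&=\frac14\sum_a\cI\big(\erf(a\sqrt t\,)\,\theta_a(t)\big).
\end{align*}
\end{theorem}

\begin{remark}
Under the hypotheses of \cite{MR1} there are no $L^2$-harmonic forms and $\cH_0=0$. Then $\pa_q=0$, and \eqref{int.3} becomes the formula of that paper; see \S\ref{ex.0}.
\end{remark}

\begin{remark}
The proof only needs Assumption~\ref{cb.1} below, which also holds for every torsion free subgroup of finite index in $\SL(2,\mathcal O_F)$. So the case $r_1=r_2=1$ left open in \cite{MR2} is included. We do not treat orbifolds or groups of $\bbQ$-rank at least two.
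\end{remark}

In case (A), the complex $\cV$ is finite dimensional and its Laplacian is that of Kostant \cite{Ko}. Let $V_{q,a,b}$ be the space of coclosed elements of degree $q$, weight $a$ and eigenvalue $b^2$, where $b>0$. In the setting of \cite{MR1} the torsion of the boundary can then be evaluated as well.

\begin{corollary}\label{int.4}
Let $X$ be an oriented real hyperbolic manifold of odd dimension and finite volume, with arbitrary cusp cross-sections. For all $\varrho$ and $\sigma$,
\begin{multline*}
\log T(X;E)=\log\tau(\bX,E,\mu_X)-\sum_q(-1)^q\log{\det}'\pa_q+\alpha\\
-\frac12\sum_{q,a,b}(-1)^q\dim V_{q,a,b}\,\log\big(a+\sqrt{a^2+b^2}\big).
\end{multline*}
\end{corollary}

For trivial coefficients, zero lies in the continuous spectrum. The formula is nevertheless very simple for knots.

\begin{corollary}\label{int.5}
Let $X$ be the complement of a hyperbolic knot in an integral homology sphere, and let $L$ be the length of the preferred longitude on the flat torus $\{r=0\}$. Then
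\[
T(X;\bbC)=\frac{\vol(X)}{\sqrt2\,L}.
\]
\end{corollary}

Our proof does not use the surgery calculus of \cite{ARS1}. As in \cite{CV,Ra}, we cut the cusps at a height $R$, apply the theorem for manifolds with boundary \cite{BM}, and let $R\to\infty$. Two difficulties arise in this limit.

The first is that eigenvalues tend to zero. They all come from the harmonic part of the constant term. We remove that part above a fixed height, in the manner of the pseudo-Laplacians of \cite{LP,CdV}, and obtain a complex with a uniform spectral gap. Krein's resolvent formula then expresses the difference as a finite determinant, in the spirit of the gluing formulas of \cite{BFK1,Vi,Le}. This determinant can be evaluated exactly, without locating any small eigenvalue.

The second is that the fibres of the cusps collapse, in general at two different rates. Here we use the cancellations of local index theory \cite{BGV,BZ} off the diagonal. They make the supertrace of the heat kernel so mildly singular that a lattice point count suffices.

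The paper is organized as follows. In \S\ref{cb.0} we describe the ends and the bases of cohomology, and in \S\ref{tc.0} we introduce the truncated complexes. The collapsing fibres are treated in \S\ref{hk.0} and the harmonic part of the constant term in \S\ref{kr.0}. In \S\ref{dg.0} we let $R$ tend to infinity. Theorem~\ref{int.2} is proved in \S\ref{cm.0}, and the corollaries in \S\ref{ex.0}.

\section{The canonical bundle on the cusp ends}\label{cb.0}

Let $\mathfrak g=\mathfrak k\oplus\fp$ be the Cartan decomposition. Choose an inner product on the space $V_\varrho$ of $\varrho$ for which $K$ acts unitarily and $\fp$ acts by self-adjoint operators. The metric of $E$ at $gK$ is given by $|v\otimes u|=|\varrho(g)^{-1}v|\,|u|$. Since $|\det\varrho|=1$, it induces a flat metric on $\det E$. We use this flat metric to define all Reidemeister torsions.

We recall the structure of the ends from \cite{Bo,GR}. They correspond to the $\Gamma$-conjugacy classes of proper cuspidal parabolic subgroups $P=NAM$. Here $A=\exp(\bbR H)$ for a unit vector $H\in\fp$. The Lie algebra of $N$ is $\fn=\fn_1\oplus\fn_2$, where $\fn_2=[\fn,\fn]$ is central and $\ad H$ is multiplication by $j\omega$ on $\fn_j$, for some $\omega>0$. Put
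\[
K_M=K\cap M,\quad X_M=M/K_M,\quad \tZ=NM/K_M,\quad \Gamma_P=\Gamma\cap P,\quad\Gamma_N=\Gamma\cap N .
\]
The group $\Gamma_P$ lies in $NM$ and has discrete image in $M$, and $\Gamma_N$ is a lattice in $N$. The manifold $Z_P=\Gamma_P\backslash\tZ$ is closed, and $Z$ is the disjoint union of the $Z_P$. The map $(r,pK_M)\mapsto p\exp(rH)K$ identifies $(r_0,\infty)\times Z_P$ with the end of $P$, for $r_0$ large. On this end the metric is $dr^2+g_r$, and $E$ is the pull-back of a flat bundle on $Z_P$ with metrics $h_r$. We call $(g_r,h_r)$ the metrics of \emph{level} $r$. They are defined for all real $r$.

\begin{assumption}\label{cb.1}
Let $\gamma=nm\in\Gamma_P$ be such that $m$ has a fixed point in $X_M$. Then $m$ acts trivially on $X_M$. Moreover, either $\dim X_M$ is even or the space $\fn^m$ of vectors fixed by $\Ad m$ has dimension at least $2$.
\end{assumption}

Such an $m$ has finite order. Note that $\fn^m\ne0$, since otherwise $\gamma$ would be conjugate to $m\neq1$ and $\Gamma$ would have torsion. In case (A) the assumption holds because $X_M$ is a point. In case (B), neatness gives $m=1$, and $\dim\fn\ge2$ unless $X$ is a surface. For torsion free subgroups of $\SL(2,\mathcal O_F)$ one has $m=\pm1$ and $\dim\fn=[F:\bbQ]$, so the assumption holds again.

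Under Assumption~\ref{cb.1}, $Z_P$ fibres over the closed manifold $\Gamma_P\backslash X_M$, and the fibres are finitely covered by $\Gamma_N\backslash N$. In particular $\chi(Z)=0$.

\subsection*{Weights and constant terms}
The bundle $\Lambda T^*\tZ\otimes V_\varrho$ is associated with the $K_M$-module $\Lambda(\fn\oplus\fp_M)^*\otimes V_\varrho$, where $\fp_M=\fp\cap\operatorname{Lie}M$. Let $W$ be the self-adjoint endomorphism given by the action of $H$ on this module plus the scalar $\frac12\tr(\ad H|_{\fn})$. Its eigenvalues are the weights. The $L^2$-norms on $\Omega(Z;E)$ at the different levels are related by
\begin{equation}\label{cb.2}
\|u\|_r=\|e^{-rW}u\|_0 .
\end{equation}

Let $\cV\subset\Omega(Z;E)$ consist of the forms whose lift to $\tZ$ is invariant under $N$, acting on the coefficients by $\varrho\otimes1$. The projection onto $\cV$ is obtained by projecting $V_\sigma$ onto $V_\sigma^{\Gamma_N}$ and then averaging over $\Gamma_N\backslash N$. It commutes with $d_Z$ and $W$, and it is orthogonal at every level.

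On $\cV$, the operator $e^{rW}$ agrees up to a scalar with the automorphism of the flat bundle induced by $\exp(rH)$. Hence $W$ commutes with $d_Z$ on $\cV$, and the Laplacian $\Delta_\cV$ does not depend on the level. It is an operator of Laplace type on a vector bundle over the union of the manifolds $\Gamma_P\backslash X_M$. Let $\cH$ be its kernel and $\cV'$ the orthogonal complement of $\cH$ in $\cV$. We obtain a decomposition into subcomplexes
\begin{equation}\label{cb.3}
\Omega(Z;E)=\cH\oplus\cV'\oplus\cV^\perp ,
\end{equation}
which is orthogonal at every level and invariant under $W$. We write $\cH_a$ and $\cV'_a$ for the parts of weight $a$, and $\cH_\pm$ for the parts of $\cH$ of positive and negative weight. The projections onto $\cH_\pm$ and $\cH_0$ are $\pr_\pm$ and $\pr_0$. The space $\cH$ always carries the inner product of level $0$. With $Q$ the operator of multiplication by the degree, we have
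\[
\theta_a(t)=\Str\big(Qe^{-t\Delta_\cV}|_{\cV'_a}\big).
\]

Given a smooth function $\phi(r)$, called a \emph{profile}, we equip $\bbR\times Z$ with the metrics $dr^2+g_{\phi(r)}$ and $h_{\phi(r)}$. The metric on $\det E$ is still flat. By \eqref{cb.3}, the de Rham complex splits orthogonally into three \emph{sectors}. Each consists of the forms $u(r)+dr\wedge v(r)$ with $u$ and $v$ in one of the three summands.

We only use profiles whose derivatives of positive order obey fixed bounds. The group $NM$ acts transitively on $\tZ$, and conjugation by $A$ adds a constant to $\phi$. Therefore the covers $\bbR\times\tZ$ and $\tZ$, with their bundles, have bounded geometry uniformly in the profile and the level. The positive constants $C$ and $c$ below are uniform in the same sense, and may change from line to line.

We shall need the Bochner formula \cite[\S4]{BZ}
\begin{equation}\label{cb.4}
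\Delta=\nabla^*\nabla+\cR_0+\cR_1 .
\end{equation}
Here $\nabla$ is the product of the Levi-Civita connection and the unitary connection halfway between the flat connection and its adjoint. The term $\cR_0$ is the Weitzenb\"ock endomorphism of the Riemannian metric. In an orthonormal frame, $\cR_1=B+\sum(e^i\wedge\iota_{e_j})\otimes B_{ij}$ with $B,B_{ij}\in\End E$.

\begin{lemma}\label{cb.5}
Let $\phi_0$ be large and $\eps=e^{-\omega\phi_0}$. Then $\Delta\ge c\,\eps^{-2}$ on $\cV^\perp$ at level $\phi_0$. The same bound holds on the $\cV^\perp$-sector of $\bbR\times Z$ for any profile $\phi\ge\phi_0$.
\end{lemma}

\begin{proof}
In an $N$-invariant orthonormal frame the connection coefficients are bounded. So \eqref{cb.4} gives $\langle\Delta u,u\rangle\ge\frac12\|\nabla^Nu\|^2-C\|u\|^2$, where $\nabla^N$ differentiates the components of $u$ along the orbits of $N$. On each $\Gamma_N\backslash N$ these components are sections of the flat unitary bundle of $\sigma$, orthogonal to the parallel sections. The metric of $\Gamma_N\backslash N$ is at most $C\eps^2$ times a fixed metric, and both are left invariant. The Poincar\'e inequality therefore gives $\|\nabla^Nu\|^2\ge c\,\eps^{-2}\|u\|^2$.
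\end{proof}

Thus $\cV^\perp$ is acyclic, and we recover the known identification $\cH=H^*(Z;E)$ \cite{Ha}. In particular
\begin{equation}\label{cb.6}
\sum_q(-1)^q\dim\cH^q=0 .
\end{equation}

\subsection*{Bases of the cohomology}
Let $\mu_Z$ be an orthonormal basis of $\cH$, and let $\pi\colon H^q(\bX;E)\to\cH^q$ be the restriction map. Consider the filtration
\[
F^q_+=\pi^{-1}(\cH^q_+)\ \subset\ F^q_0=\pi^{-1}(\cH^q_+\oplus\cH^q_0)\ \subset\ H^q(\bX;E).
\]
We shall see in \eqref{kr.8} that $F^q_+$ consists of the classes having a closed $L^2$ representative on $X$. We give it the norm of the smallest such representative, which is $L^2$-harmonic. The basis $\mu_X^q=(\mu^q_+,\mu^q_0,\mu^q_-)$ is chosen as follows:
\begin{itemize}
\item $\mu^q_+$ is an orthonormal basis of $F^q_+$;
\item $\mu^q_0\subset F^q_0$ is mapped by $\pr_0\pi$ to an orthonormal basis of $\pr_0\pi(F^q_0)$;
\item $\mu^q_-$ is mapped by $\pr_-\pi$ to an orthonormal basis of $U^q:=\pr_-\pi(H^q(\bX;E))$.
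\end{itemize}
Two such bases differ by a matrix whose determinant has modulus one.

Let $\eta(r)$ be a cut-off function supported in the ends and equal to $1$ for large $r$. For $v\in\cH^q_-$, the form $d(\eta v)$ has compact support. We define $\pa_qv$ to be its orthogonal projection onto the $L^2$-harmonic forms. This does not depend on $\eta$. If $\pa_q=0$, then $\det'\pa_q=1$ by convention.

Until \S\ref{cm.0}, we place the origin of $r$ far out in the cusps. More precisely, we assume that the ends contain $\{r\ge-2\}$, and that the Laplacian on $\cV'\oplus\cV^\perp$ has a common positive lower bound at all levels $\ge-2$. We extend $r$ by $-2$ to the rest of $X$.

\section{The truncated metrics and the truncated complexes}\label{tc.0}

Fix a smooth nondecreasing function $\psi$ with $\psi(u)=u$ for $u\le-3$ and $\psi$ constant for $u\ge-2$. For a large integer $R$, put
\[
\phi_R(r)=R+\psi(r-R),\qquad R^*=\phi_R(R).
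\]
Let $X_R$ be the manifold $\{r\le R\}$ with the metrics of profile $\phi_R$ on its ends. These metrics are products on $[R-2,R]\times Z$. We also put $\phi_\infty(r)=r$, $X_\infty=X$ and $X_0=\{r\le0\}$.

All de Rham complexes below are Hilbert complexes \cite{BL} in which $d$ has its maximal domain. On a manifold with boundary, this means absolute boundary conditions. For $R\le\infty$ we consider, besides the complex of $X_R$, three other complexes:
\begin{itemize}
\item $\cE_R$ is the $\cH$-sector of $[0,R]\times Z$;
\item $\cM_R$ is the sum of the other two sectors of $[0,R]\times Z$;
\item $\cC_R$ is defined like the complex of $X_R$, except that the $\cH$-sector is present only for $r\le0$. No condition at $r=0$ is imposed on that sector in the domain of $d$.
\end{itemize}
The Hilbert space of $X_R$ is the orthogonal sum of those of $\cC_R$ and $\cE_R$.

Let $u$ lie in the domain of $d$ for $\cC_R$ or $\cE_R$, and let $f+dr\wedge g$ be its $\cH$-component near $r=0$. The differential of this component is $dr\wedge f'$. Hence $\bv u:=f(0)\in\cH$ is well defined and continuous in the graph norm, and $\bv d=0$. We have
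\begin{equation}\label{tc.1}
\dom d_{X_R}=\{(u,v)\in\dom d_{\cC_R}\oplus\dom d_{\cE_R}\ :\ \bv u=\bv v\}.
\end{equation}
For $\cA=\cC_R$ or $\cE_R$ and $\lambda>0$, define a positive operator $\sG^q_\cA(\lambda)$ on $\cH^q$ by
\begin{equation}\label{tc.2}
\langle\sG^q_\cA(\lambda)^{-1}v,v\rangle=\min\{\|du\|^2+\lambda\|u\|^2\ :\ \bv u=v\}.
\end{equation}
We write $\|\cdot\|_\cA$ for the norm of harmonic representatives on the cohomology of a complex $\cA$, and $\Gram_\cA$ for the corresponding Gram determinant.

\begin{proposition}\label{tc.3}
\begin{enumerate}
\item For $R\le\infty$, restriction to $X_0$ identifies the cohomology of $\cC_R$ with $H^*(\bX;E)$, and $\bv$ induces $\pi$.
\item The Laplacian of $\cC_R$ has no spectrum in $(0,c)$, with $c$ independent of $R\le\infty$.
\item As $R\to\infty$ with $\lambda>0$ fixed, $\|\cdot\|_{\cC_R}\to\|\cdot\|_{\cC_\infty}$, $\sG_{\cC_R}(\lambda)\to\sG_{\cC_\infty}(\lambda)$, and
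\[
\sG_{\cE_R}(\lambda)\to\sG_{\cE_\infty}(\lambda)=\big(\sqrt{W^2+\lambda}-W\big)^{-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct a bounded contraction of the two acyclic sectors. On $\cV'\oplus\cV^\perp$, let $S_\phi=d_Z^*\Delta_Z^{-1}$ at level $\phi\ge-2$. It is uniformly bounded. Let $\Pi_\phi$ be the orthogonal projection onto $\ker d_Z$ at that level, so that $S_\phi=(1-\Pi_\phi)S_0\Pi_\phi$. By \eqref{cb.2},
\[
\pa_\phi\Pi_\phi=-2\Pi_\phi W(1-\Pi_\phi),\qquad\text{hence}\qquad
\pa_\phi S_\phi=2\Pi_\phi WS_\phi-2S_\phi W(1-\Pi_\phi).
\]
So $\pa_\phi S_\phi$ is uniformly bounded too. Let $S=S_{\phi_R(r)}$ act on the cylinder, anticommuting with $dr\wedge$, and let $\dot S$ be its derivative in $r$. Then $dS+Sd=1+dr\wedge\dot S$. This operator commutes with $d$ and has inverse $1-dr\wedge\dot S$. Put $\cS=S(1-dr\wedge\dot S)$, and extend it by zero to the $\cH$-sector. Then $\cS$ acts pointwise in $r$, is uniformly bounded, and satisfies $d\cS+\cS d=\Pi'$, where $\Pi'$ is the projection onto the acyclic sectors. By density of smooth forms, this identity holds on the domain of $d$.

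Let $\eta_j(r)$ be translates of one cut-off function, passing from $0$ to $1$ inside $(j,j+1)$. Put
\[
\Phi_j=1-d\,\eta_j\cS-\eta_j\cS d=1-\eta_j\Pi'-\eta_j'\,dr\wedge\cS .
\]
This is a bounded chain map which commutes with $\bv$.

The form $\Phi_{-1}u$ vanishes for $r>0$ and depends only on $u|_{X_0}$. So $\Phi_{-1}$ defines a chain map from the complex of $X_0$ to $\cC_R$, and it is a homotopy inverse of the restriction. This proves (1).

For (2) we use the homotopy invariance of spectral gaps, as in \cite{GS}. Given $u$ in the domain of $\cC_R$, choose $u'$ on $X_0$ with $du'=du|_{X_0}$ and $\|u'\|\le C\|du\|$. Then $w=\Phi_{-1}u'+\eta_{-1}\cS du$ satisfies $dw=du$ and $\|w\|\le C\|du\|$. This gives (2).

For $0\le j\le R-4$, the operator $\Phi_j$ maps $\cC_R$ to $\cC_\infty$ and $\cC_\infty$ to $\cC_R$, without changing the restriction to $X_0$. It satisfies $\|\Phi_ju\|^2\le\|u\|^2+C\|1_{[j,j+1]}u\|^2$. Averaging over $j$, we find for each $u$ an index $j$ such that
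\[
\|d\Phi_ju\|^2+\lambda\|\Phi_ju\|^2\le(1+C/R)\big(\|du\|^2+\lambda\|u\|^2\big).
\]
This proves the first two limits in (3). For $\cE_R$ the same argument works with multiplication by $1-\eta_j$ in place of $\Phi_j$, and $C$ then depends on $\lambda$. Finally, in weight $a$ the minimizer in \eqref{tc.2} for $\cE_\infty$ is $\exp\big((a-\sqrt{a^2+\lambda})r\big)v$. This gives the stated value.
\end{proof}

\subsection*{Local traces}
Let $J$ denote one of the sets $\{j\le r<j+1\}$, with $j$ an integer. For any of our complexes put
\[
\theta_\cA(t;J)=\Str\big(Q\,1_Je^{-t\Delta}1_J\big).
\]
Let $\theta_\cA(t)$ be the sum over $J$ or, if $R=\infty$, the constant term of the trace over $\{r\le\ell\}$.

At levels $\phi\geq-2$ the diameter of $Z_P$ is bounded. Packing translates of a fundamental domain into a ball, we get
\begin{equation}\label{tc.4}
\vol(Z_P,g_\phi)\cdot\#\{\gamma\in\Gamma_P:\dist(x,\gamma x)\le u\}\le Ce^{Cu}
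\end{equation}
for $x$ of level $\phi$ in $\bbR\times\tZ$ or $\tZ$. On these covers, the heat kernel is bounded by $Ct^{-d/2}e^{-c\dist^2/t}$ for $t\le1$, and its short time expansion near the diagonal holds uniformly \cite{Do,BGV}.

\begin{lemma}\label{tc.5}
Consider the complexes above, the cylinders $\bbR\times Z$ and product half-cylinders of profile $\ge-2$, and their sectors.
\begin{enumerate}
\item For $t\le1$ we have $\Tr(1_Je^{-t\Delta}1_J)\le Ct^{-d/2}$. The same bound holds for the heat trace of $Z$ at any level $\ge-2$.
\item If two of the complexes agree within distance $\ell\ge\frac12$ of $J$ in the variable $r$, then $\|1_J(e^{-t\Delta}-e^{-t\Delta'})1_J\|_1\le Ce^{-c\ell^2/t}$ for all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Z$ and for the cylinders, (1) follows from the Gaussian bound and \eqref{tc.4}. For product half-cylinders it follows by reflection. It also holds for a fixed compact manifold with boundary, and it passes to sectors. Within distance $\frac12$ of $J$, each of our complexes agrees with a direct sum of such models.

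We now use finite propagation speed \cite{CGT}. Let $D=d+d^*$. A Lipschitz function $\eta(r)$ preserves the domain of $D$, and $\|[D,\eta]\|\le\sup|\eta'|$. So if the Fourier transform of $f$ is supported in $(-\ell,\ell)$, then $f(D)1_J$ depends only on the complex within distance $\ell$ of $J$.

Convolve $(1+x^2)^{-d}$ with a nonzero, nonnegative Schwartz function whose Fourier transform is supported in $(-\frac12,\frac12)$. The result is bounded above and below by multiples of $(1+x^2)^{-d}$. So the bound $\Tr(1_J(1+\Delta)^{-d}1_J)\le C$, which holds for the models by (1), holds for all our complexes.

Finally, cut off the Fourier transform of $e^{-tx^2}$ smoothly, with the transition in $[\ell/2,\ell)$. The part that is removed is bounded by $Ce^{-c\ell^2/t}(1+x^2)^{-d}$. This proves (2), and (1) follows in general.
\end{proof}

\subsection*{The functional $\cI$}
Call $g$ \emph{regular} if $g(t)=\sum_{i=0}^dc_it^{-i/2}+g_1(t)$ with $g_1=O(t^{1/16})$ as $t\to0$, and $g(t)=c_\infty+O(t^{-1/2})$ as $t\to\infty$. Then, with $\gamma_0$ the Euler constant,
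\begin{equation}\label{tc.6}
\cI(g)=\gamma_0(c_0-c_\infty)-\sum_{i\ge1}\frac{2c_i}{i}+\int_0^1g_1\frac{dt}t+\int_1^\infty(g-c_\infty)\frac{dt}t .
\end{equation}
The part of this expression coming from $(0,1]$ is continuous for the norm
\[
\|g\|_*=\sum_i|c_i|+\sup_{t\le1}t^{-1/16}|g_1(t)| .
\]
We have $\cI(1)=0$ and $\cI(e^{-t\lambda})=-\log\lambda$. Moreover,
\begin{equation}\label{tc.7}
\cI(e^{-t\lambda}g)=\cI(g)-c_\infty\log\lambda+o(1)\qquad\text{as }\lambda\searrow0 .
\end{equation}
Writing $\erf(a\sqrt t)=2\sqrt{t/\pi}\int_0^ae^{-tu^2}du$ gives, as in \cite{ARS2,MR1},
\begin{equation}\label{tc.8}
\cI\big(e^{-tb^2}\erf(a\sqrt t\,)\big)=2\log\frac{a+\sqrt{a^2+b^2}}{b}\qquad(b>0).
\end{equation}

Consider lastly the de Rham complex of $[0,\infty)$ with the measure $e^{-2ar}dr$. Its two Laplacians are conjugate to $-\pa_r^2+a^2$, with the boundary conditions $u'+au=0$ and $u=0$ respectively. With $z_a=\sqrt{a^2+\lambda}$, their resolvents at $-\lambda$ differ by the kernel $e^{-z_a(r+r')}/(z_a-a)$. Taking the trace and inverting the Laplace transform, we get
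\begin{equation}\label{tc.9}
\Str e^{-t\Delta}=\tfrac12+\tfrac12\erf(a\sqrt t\,).
\end{equation}
The regularized trace in degree one is $-\frac14e^{-ta^2}$. Hence
\begin{equation}\label{tc.10}
\theta_{\cE_\infty}(t)=\sum_{q,a}(-1)^q\dim\cH^q_a\Big(\frac q2+\frac q2\erf(a\sqrt t\,)+\frac14e^{-ta^2}\Big).
\end{equation}

\section{Heat kernel estimates along the collapsing fibres}\label{hk.0}

In this section we fix one cusp and work on $\bbR\times\tZ$ with a profile, or on $\tZ$ at some level. Let $K_t$ be the heat kernel on $V_\varrho$-valued forms. For $p\in NM$ put
\[
f_t(x,p)=\str\big(Q\,p^{-1}K_t(px,x)\big).
\]
Suppose that $p=nm$, where $m$ acts trivially on $X_M$. Conjugate by an element of $NAM$ that moves $x$ to the base point of level $0$. Then $p$ becomes $\exp(\xi)k$, with $\xi\in\fn$ and $k\in K_M$. For a small constant $\rho_0$, the distance from $x$ to $px$ is comparable to $|\xi|$ if $|\xi|\le\rho_0$, and it is at least $c$ otherwise.

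Put $\nu=\dim\fn$ and $\nu'=\dim\fn^m$. Let $d_k$ be the dimension of the space of tangent vectors at $x$ fixed by $k$. Its codimension is $\nu-\nu'$. Put $e=1$ if $d_k$ is even, and $e=0$ otherwise.

\begin{lemma}\label{hk.1}
For $s=\sqrt t\le1$ and $|\xi|\le\rho_0$,
\[
|f_t(x,p)|\le Cs^{\nu'+e-1-\nu}e^{-c|\xi|^2/t}+Cs .
\]
Moreover $f_t(x,1)=c_1t^{-1/2}+c_0+O(t^{1/2})$, with $c_0$ and $c_1$ uniformly bounded.
\end{lemma}

\begin{proof}
Use $N$-invariant orthonormal frames near $x$, so that $p$ acts by the matrix of $k$. Let $\cF_j$ be spanned by the products of at most $j$ operators $e^i\wedge\iota_{e_l}$, tensored with arbitrary endomorphisms of $V_\varrho$. Then $Q$, $\cR_1$ and the coefficients of $\nabla$ lie in $\cF_1$, and $\cR_0$ lies in $\cF_2$. We have
\begin{equation}\label{hk.2}
\str(k^{-1}B)=0\qquad\text{for }B\in\cF_j,\ j<d_k .
\end{equation}
Indeed, the supertrace of a matrix $g$ on the exterior algebra is $\det(1-g)$, and $\det(1-k^{-1}e^{s_1B_1}\cdots e^{s_jB_j})$ vanishes to order at least $d_k$ at $s_1=\dots=s_j=0$.

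Take normal coordinates $y$ at $x$, and let $d'$ be the dimension of the manifold. Then
\[
K_t(y,x)\sim(4\pi t)^{-d'/2}e^{-|y|^2/4t}\sum_jt^ju_j(y).
\]
Here $u_0(0)=1$ and $(\nabla_{y\cdot\pa}+j+\kappa(y))u_j=-\Delta u_{j-1}$, with $\kappa$ a scalar function vanishing at $0$ \cite[\S2.5]{BGV}. By \eqref{cb.4} and induction on $j$ and $l$, the Taylor coefficients of $u_j$ of order $l$ lie in $\cF_{2j+l}$. So \eqref{hk.2} shows that $\str(Qk^{-1}u_j(y))$ vanishes at $0$ to order at least $d_k-1-2j$.

If $d_k$ is even, we gain one order. Let $u^0_j$ be the heat coefficients of $\nabla^*\nabla+\cR_0$. The same induction shows that the Taylor coefficients of $u_j-u_j^0$ of order $l$ lie in $\cF_{2j+l-1}$. Also, $u_j^0$ commutes with the Hodge star. Conjugation by the star multiplies $Q-d'/2$ by $-1$, the grading by $(-1)^{d'}$, and $k$ by $(-1)^{d'-d_k}$. Hence $\str((Q-d'/2)k^{-1}u^0_j)=0$, and
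\[
\str(Qk^{-1}u_j)=\tfrac{d'}2\str(k^{-1}u_j^0)+\str\big(Qk^{-1}(u_j-u_j^0)\big).
\]
By \eqref{hk.2}, this vanishes to order at least $d_k-2j$.

In both cases, each term of the expansion of $f_t$ is $O(s^{d_k+e-1-d'}e^{-|y|^2/8t})$, and $d'-d_k=\nu-\nu'$. We stop the expansion when the remainder is $O(s)$. For $p=1$ we have $d_k=d'$ and $y=0$, so the terms with $2j<d'-1$ vanish. This gives the last assertion.
\end{proof}

Let $\theta^\perp(t;J)$ be the contribution of the $\cV^\perp$-sector to $\theta_{\cM_R}(t;J)$. Let $\theta_{Z,\phi}(t)$ be the supertrace of $Qe^{-t\Delta}$ on $Z$ at level $\phi$, and let $\theta^\perp_{Z,\phi}$ be its part on $\cV^\perp$.

\begin{proposition}\label{hk.3}
Let $R\le\infty$, let $J=\{j\le r<j+1\}$ with $j$ large, and put $\eps=e^{-\omega j}$. Set
\[
g=\theta^\perp(\cdot\,;J)\quad\text{if }j\le R-2,\qquad
g=\theta^\perp(\cdot\,;J)-\tfrac12\theta^\perp_{Z,R^*}\quad\text{if }j=R-1 .
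\]
Then $\|g\|_*\le C\eps^{1/4}$, and $|g(t)|\le C\eps$ for $t\ge1$.

If $\dim\fn^m\ge2$ for all $m$ as in Assumption~\ref{cb.1}, then in addition $\cI(\theta^\perp_{Z,\phi})\to0$ as $\phi\to\infty$.
\end{proposition}

\begin{proof}
\emph{Times $t\ge\eps$.} The local trace $\Tr(1_Je^{-t\Delta}1_J)$ of the $\cV^\perp$-sector decreases with $t$. At $t=\eps$, Lemma~\ref{tc.5} allows us to replace $\cM_R$ by a cylinder or a product half-cylinder of profile $\ge j-C$, with an error $O(e^{-c/\eps})$. On that model $\Delta\ge c\eps^{-2}$ by Lemma~\ref{cb.5}, so the local trace is at most $C\eps^{-d/2}e^{-c/\eps}$. Arguing in the same way on $Z$, we get
\begin{equation}\label{hk.4}
|\theta^\perp(t;J)|\le Ce^{-c/\eps},\qquad|\theta^\perp_{Z,\phi}(t)|\le Ce^{-ct/\eps^2}\qquad(t\ge\eps,\ |\phi-j|\le C).
\end{equation}

\emph{Times $t\le\eps$, with $j=R-1$.} Up to $O(e^{-c/t})$, we may work on the product $(-\infty,R]\times Z$. Its $\cV^\perp$-sector is the tensor product of the complex of a half-line with the acyclic complex $\cV^\perp$. By \eqref{tc.9} with $a=0$, it contributes $(\frac12+O(e^{-c/t}))\,\theta^\perp_{Z,R^*}(t)$. So $g(t)=O(e^{-c/t})$. Together with \eqref{hk.4}, this settles the case $j=R-1$.

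\emph{Times $t\le\eps$, with $j\le R-2$.} Up to $O(e^{-c/t})$, we may work on a cylinder $\bbR\times Z_P$. Then $\theta^\perp(t;J)$ is the integral over $x\in J$ of
\begin{equation}\label{hk.5}
\sum_{\gamma\in\Gamma_P}\tr\sigma(\gamma^{-1})\,f_t(x,\gamma)
-\sum_{\gamma\in\Gamma_N\backslash\Gamma_P}\frac{\tr\big(\sigma(\gamma^{-1})|V_\sigma^{\Gamma_N}\big)}{\vol(\Gamma_N\backslash N)}\int_Nf_t(x,n\gamma)\,dn .
\end{equation}
Some elements move $x$ by at least $c$, namely those acting nontrivially on $X_M$ and those with $|\xi|>\rho_0$. By the Gaussian bound and \eqref{tc.4}, they contribute $O(e^{-c/t})$ to both sums. The remainder $Cs$ in Lemma~\ref{hk.1} contributes $O(s)$, again by \eqref{tc.4}.

We are left with the finitely many cosets $\Gamma_N\gamma_0$ for which $\gamma_0=n_0m$ acts trivially on $X_M$. For them,
\[
\nu'+e\ge2 ,
\]
because $\nu'\ge1$, and because $d_k=2+\dim X_M$ is even if $\nu'=1$, by Assumption~\ref{cb.1}. The volume of $J$ is comparable to that of its fibres. So the second sum in \eqref{hk.5} contributes at most
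\[
Cs^{\nu'+e-1-\nu}\int_\fn e^{-c|\xi|^2/t}d\xi\le Cs .
\]
The term $\gamma=1$ of the first sum contributes $c_1t^{-1/2}+c_0+O(s)$, with $|c_i|\le C\vol(J)\le C\eps$.

It remains to sum over $\gamma\ne1$ in one coset. Put $\nu_i=\dim\fn_i$ and $\nu_i'=\dim\fn_i^m$. Let $n_x\in\Gamma_N\backslash N$ be the fibre coordinate of $x$, and write
\[
n_x^{-1}\gamma n_x=\exp(\xi_1+\xi_2)\,m,\qquad\xi_i\in\fn_i .
\]
The base coordinate stays in a compact set. Hence $|\xi|^2$ is comparable to $\eps^2|\xi_1|^2+\eps^4|\xi_2|^2$, and the fibre measure is comparable to $\eps^{\nu_1+2\nu_2}dn_x$.

Let $\Lambda_1\subset\fn_1$ be the projection of $\log\Gamma_N$, and let $\Lambda_2=\fn_2\cap\log\Gamma_N$. Both are lattices. For a given $\xi_1$, the vector $\xi_2$ runs through a coset of $\Lambda_2$. The vector $\xi_1$ runs through $y_0+(\Ad m-1)x_1+\Lambda_1$, where $y_0$ and $x_1$ are the components of $\log n_0$ and $\log n_x$ in $\fn_1$. The map $\Ad m-1$ sends the torus $\fn_1/\Lambda_1$ onto a subtorus of dimension $\nu_1-\nu_1'$. We sum the Gaussian over $\Lambda_2$, integrate it along that subtorus, and sum over the remaining lattice of rank $\nu_1'$. This gives
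\begin{equation}\label{hk.6}
\int_J\sum_\gamma e^{-c|\xi|^2/t}dx\le C(s+\eps^2)^{\nu_2}\,s^{\nu_1-\nu_1'}(s+\eps)^{\nu_1'} .
\end{equation}

Since $\Gamma_P$ acts freely and cocompactly on $\tZ$, we have $|\xi|\ge c\eps^2$. If $\nu_2'=0$, we even have $|\xi|\ge c\eps$. This is clear if $m=1$, for then $\fn_2=0$. If $m\neq1$, the values of $\xi_1$ form a closed set. They avoid $0$, since $\exp(\xi_2)m$ is conjugate to the torsion element $m$.

Use half of the Gaussian for these lower bounds and the other half for \eqref{hk.6}. By Lemma~\ref{hk.1}, the coset contributes at most
\[
C\,s^{\nu_2'+e-1}(s+\eps)^{\nu_1'}\,(1+\eps^2/s)^{\nu_2}\,e^{-c\eps^{2i}/s^2},
\]
where we may always take $i=2$, and $i=1$ if $\nu_2'=0$. There are two cases.
\begin{itemize}
\item If $\nu_2'+e\ge1$, this is at most $C(s+\eps)(s/\eps^2)^{1/8}$. As $s\le\eps^{1/2}$, it is $O(\eps^{1/4}t^{1/16})$.
\item If $\nu_2'=e=0$, then $\nu_1'\ge2$, and it is at most $Cs(1+\eps/s)^{2+\nu_2}e^{-c\eps^2/s^2}\le Cs$.
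\end{itemize}

Altogether, $g(t)=c_1t^{-1/2}+c_0+O(\eps^{1/4}t^{1/16})$ for $t\le\eps$. The same holds for $\eps\le t\le1$, by \eqref{hk.4} and $|c_i|\le C\eps$. This proves the first statement.

If $\nu'\ge2$ for all $m$, the last argument applies without change to $Z$ at level $\phi$ in place of $J$. It gives $\|\theta^\perp_{Z,\phi}\|_*\to0$. The second statement then follows from \eqref{hk.4} and \eqref{tc.6}.
\end{proof}

\section{Splitting off the cohomology of the boundary}\label{kr.0}

We now compare $X_R$ with $\cC_R\oplus\cE_R$. For $R\le\infty$, put
\[
\Xi_R(t)=\sum_J\big(\theta_{X_R}(t;J)-\theta_{\cC_R}(t;J)-\theta_{\cE_R}(t;J)\big).
\]
The two complexes agree away from $r=0$. By Lemma~\ref{tc.5}, the term of index $j\ge1$ is $O(e^{-cj^2/t})$, so the sum converges. For $j<R/2$, the terms of $\Xi_R$ and $\Xi_\infty$ differ by $O(e^{-cR^2/t})$. Hence
\begin{equation}\label{kr.1}
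|\Xi_R(t)-\Xi_\infty(t)|\le C\sqrt t\,e^{-cR^2/t}.
\end{equation}
By the same lemma, $\Xi_R(t)$ agrees up to $O(e^{-c/t})$ with the corresponding quantity for the $\cH$-sector of the whole line, cut at $0$. The two half-lines are given by \eqref{tc.10} with $a$ and with $-a$. So, as $t\to0$,
\begin{equation}\label{kr.2}
\Xi_R(t)=-\sum_q(-1)^q\big(q+\tfrac12\big)\dim\cH^q+O(t).
\end{equation}

We shall use one more description of $\sG$. Equip $\dom d$ with the inner product $\langle du,du'\rangle+\lambda\langle u,u'\rangle$, and let $\bv^\dagger$ be the adjoint of $\bv$. Then \eqref{tc.2} means that $\sG=\bv\bv^\dagger$. Decompose $\dom d$ into its harmonic, exact and coexact parts, and recall that $\bv d=0$. For $\cC_R$, Proposition~\ref{tc.3} then gives
\begin{equation}\label{kr.3}
\sG^q_{\cC_R}(\lambda)=\lambda^{-1}\pi\pi^*+\sG_1(\lambda),\qquad
\sG_1(\lambda)=(\bv d^{-1})\,\Delta(\Delta+\lambda)^{-1}(\bv d^{-1})^* .
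\end{equation}
Here $\pi^*$ is the adjoint for $\|\cdot\|_{\cC_R}$, and $d^{-1}$ is the bounded map sending an exact form to its coexact primitive. Because of the spectral gap, $\sG_1$ is holomorphic near $\lambda=0$.

\begin{proposition}\label{kr.4}
For $R\le\infty$ the function $\Xi_R$ is regular, and for $\lambda>0$,
\begin{equation}\label{kr.5}
\cI(e^{-t\lambda}\Xi_R)=\sum_q(-1)^q\log\det\Big(\lambda^{q+1}\big(\sG^q_{\cC_R}(\lambda)+\sG^q_{\cE_R}(\lambda)\big)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Fix a degree $q$, and put $\sG^q=\sG^q_{\cC_R}+\sG^q_{\cE_R}$. Let $A$ and $A'$ be the operators $d^*d$ of $\cC_R\oplus\cE_R$ and of $X_R$. By \eqref{tc.1}, the form domain of $A'$ is the kernel of $\mathsf B(u,v)=\bv u-\bv v$ in the form domain of $A$. Moreover $\mathsf B\mathsf B^\dagger=\sG^q$.

The vector $(A'+\lambda)^{-1}f$ is the projection of $(A+\lambda)^{-1}f$ onto $\ker\mathsf B$, for the inner product above. This is Krein's formula:
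\[
(A+\lambda)^{-1}-(A'+\lambda)^{-1}=\mathsf B^\dagger(\sG^q)^{-1}\mathsf B(A+\lambda)^{-1}.
\]
Now $\mathsf B(A+\lambda)^{-1}$ is the $L^2$-adjoint $(\mathsf B^\dagger)^*$ of $\mathsf B^\dagger$, and $\pa_\lambda\sG^q=-(\mathsf B^\dagger)^*\mathsf B^\dagger$. Therefore
\begin{equation}\label{kr.6}
\Tr\big((A'+\lambda)^{-1}-(A+\lambda)^{-1}\big)=\pa_\lambda\log\det\sG^q(\lambda).
\end{equation}
The difference of resolvents has rank at most $\dim\cH^q$. So its trace norm is $O(1/|\lambda|)$ in the sector $|\arg\lambda|\le3\pi/4$. By the Dunford calculus, \eqref{kr.6} is the Laplace transform of $\Tr(e^{-tA'}-e^{-tA})$.

Suppose first that $R<\infty$. The heat operators of all three complexes are then of trace class, by Lemma~\ref{tc.5}. In $\theta$, a harmonic form of degree $q$ is counted with the coefficient $(-1)^qq$. A coexact eigenform of degree $q$, together with its differential, is counted with the coefficient $(-1)^{q+1}$. The complexes $X_R$ and $\cC_R$ have the same cohomology, and that of $\cE_R$ is $\cH$. Also, $\ker A'$ has codimension $\dim\cH^q$ in $\ker A$, because constant forms are closed in $\cE_R$. It follows that
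\begin{equation}\label{kr.7}
\int_0^\infty e^{-t\lambda}\Xi_R(t)\,dt=-\sum_q(-1)^q\Big(\frac{q+1}{\lambda}\dim\cH^q+\pa_\lambda\log\det\sG^q(\lambda)\Big).
\end{equation}
So the two sides of \eqref{kr.5} have the same derivative.

To find the constant, let $\lambda\to\infty$. By \eqref{kr.2}, the left side of \eqref{kr.5} is a multiple of $\log\lambda$ up to $o(1)$. Each minimum in \eqref{tc.2} lies between the minima of the weighted energy $\int(|f'|^2+\lambda|f|^2)$ on a unit interval next to $0$, with $f$ free or zero at the other end. Both are $(\sqrt\lambda+O(1))|v|^2$. Thus $\sqrt\lambda\,\sG^q\to2$, and the right side of \eqref{kr.5} has constant term $\log2\sum_q(-1)^q\dim\cH^q$. This is zero by \eqref{cb.6}. Hence \eqref{kr.5} holds for $R<\infty$.

For $R=\infty$, \eqref{kr.5} follows from \eqref{kr.1} and Proposition~\ref{tc.3}(3). Differentiating it gives \eqref{kr.7} for $R=\infty$ as well.

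Only the behaviour of $\Xi_\infty$ for large $t$ is left. The right side of \eqref{kr.7} is holomorphic and $O(1/|\lambda|)$ for $|\arg\lambda|\le3\pi/4$. By \eqref{kr.3} and Proposition~\ref{tc.3}(3), $\det\sG^q$ is a nonzero meromorphic function of $\sqrt\lambda$ near $0$. So that right side equals $c_\infty/\lambda+O(|\lambda|^{-1/2})$ there, for some constant $c_\infty$. Inverting the Laplace transform along the boundary of the sector, indented at radius $1/t$, gives $\Xi_\infty(t)=c_\infty+O(t^{-1/2})$.
\end{proof}

By \eqref{tc.1}, a closed form on $X_R$ is a pair $(u,\bv u+dr\wedge g)$ with $u$ closed in $\cC_R$. Minimizing its norm, we find for a class $w\in H^q(\bX;E)$ that
\begin{equation}\label{kr.8}
\|w\|^2_{X_R}=\|w\|^2_{\cC_R}+\langle\mathsf m_R\pi w,\pi w\rangle,\qquad\mathsf m_R=\int_0^Re^{-2\phi_R(r)W}dr .
\end{equation}
For $R=\infty$, this is finite exactly when $w\in F_+^q$, and then $\mathsf m_\infty=(2W)^{-1}$ on $\cH_+$.

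\begin{proposition}\label{kr.9}
For $R<\infty$,
\[
\cI(\theta_{X_R})-\cI(\theta_{\cC_R})=\sum_q(-1)^q\log\frac{\Gram_{X_R}(\mu_X^q)}{\Gram_{\cC_R}(\mu_X^q)}+R^*\Str(W|_\cH).
\]
\end{proposition}

\begin{proof}
As in \eqref{kr.3}, we have $\sG_{\cE_R}(\lambda)=\lambda^{-1}\mathsf m_R^{-1}+O(1)$. By \eqref{kr.5} and \eqref{tc.7},
\[
\cI(\Xi_R)=\sum_q(-1)^q\log\det\big((\pi\pi^*+\mathsf m_R^{-1})|_{\cH^q}\big).
\]
In weight $a$, the nonzero spectrum of $\cE_R$ is that of $(\pa_r+a\phi_R')(-\pa_r+a\phi_R')$ on $[0,R]$ with Dirichlet conditions. The determinant of such an operator is $2y(R)$, where $y$ is the null solution with $y(0)=0$ and $y'(0)=1$ \cite{BFK2}. Here $y(r)=e^{a\phi_R(r)}\int_0^re^{-2a\phi_R}$. Hence
\[
\cI(\theta_{\cE_R})=\sum_q(-1)^q\log\det\big(2e^{R^*W}\mathsf m_R|_{\cH^q}\big).
\]
Add the two formulas and use \eqref{cb.6}. By \eqref{kr.8}, $\det(1+\mathsf m_R\pi\pi^*)=\det(1+\pi^*\mathsf m_R\pi)$ is the ratio of the Gram determinants.
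\end{proof}

\begin{proposition}\label{kr.10}
We have
\[
\cI(\Xi_\infty+\theta_{\cE_\infty})=2\alpha-\sum_q(-1)^q\big(\log\Gram_{\cC_\infty}(\mu_X^q)+2\log{\det}'\pa_q\big).
\]
\end{proposition}

\begin{proof}
Put $z=\sqrt\lambda$, $z_a=\sqrt{a^2+\lambda}$ and $L=\sqrt{W^2+\lambda}-W$. Combine \eqref{kr.5}, \eqref{tc.10} and \eqref{tc.8}, using $\lambda=(z_a-a)(z_a+a)$. We find that $\cI(e^{-t\lambda}(\Xi_\infty+\theta_{\cE_\infty}))$ equals
\begin{equation}\label{kr.11}
\sum_q(-1)^q\Big(\log\det(1+L\sG^q_{\cC_\infty})+\sum_a\dim\cH^q_a\big((q+1)\log(z_a+a)-\tfrac12\log z_a\big)\Big).
\end{equation}
By \eqref{tc.7}, we have to find the constant term of this expression as $z\to0$.

Fix $q$. By \eqref{kr.3},
\[
\det(1+L\sG^q_{\cC_\infty})=\det\Theta\cdot\det\big(1+z^{-2}\pi^*L^{1/2}\Theta^{-1}L^{1/2}\pi\big),\qquad\Theta=1+L^{1/2}\sG_1L^{1/2}.
\]
As $z\to0$, $L$ tends to $L_0=2|W|\pr_-$. So $\Theta$ tends to the identity on $\cH_+\oplus\cH_0$, and to $L_0^{1/2}\cN L_0^{1/2}$ on $\cH_-$, where
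\[
\cN=(2|W|)^{-1}+\pr_-\sG_1(0)\pr_-\quad\text{on }\cH^q_- .
\]

The second determinant is the Gram determinant of $\mu_X^q$ for the quadratic form
\[
\|w\|^2_{\cC_\infty}+\|\Theta^{-1/2}z^{-1}L^{1/2}\pi w\|^2,
\]
divided by $\Gram_{\cC_\infty}(\mu^q_X)$. The operator $z^{-1}L^{1/2}$ is asymptotic to $(2W)^{-1/2}$ on $\cH_+$, to $z^{-1/2}$ on $\cH_0$, and to $z^{-1}L_0^{1/2}$ on $\cH_-$. Multiply the vectors of $\mu^q_0$ by $z^{1/2}$ and those of $\mu^q_-$ by $z$. The Gram matrix then tends to a block diagonal matrix. Its first block is the identity by \eqref{kr.8}, and its second block is the identity by the choice of $\mu^q_0$. Its third block is the compression of $\cN^{-1}$ to $U^q$.

Let $p$ be the orthogonal projection of $\cH^q_-$ onto the complement of $U^q$, and regard $p\cN p$ as an operator on that complement. Jacobi's identity for complementary minors says that $\det\cN$ times the determinant of the third block equals $\det(p\cN p)$. So, for some integer $k$,
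\begin{equation}\label{kr.12}
\det(1+L\sG^q_{\cC_\infty})\sim z^{-k}\,\frac{\det(2|W|\,|_{\cH^q_-})\,\det(p\cN p)}{\Gram_{\cC_\infty}(\mu_X^q)} .
\end{equation}

We next identify $\det(p\cN p)$. For $v\in\cH^q_-$, the number $\|\pa_qv\|$ is the distance from the closed form $d(\eta v)$ to the range of $d$ on $X$. Take $\eta$ supported in $r>0$, and split a form in $\dom d_X$ as in \eqref{tc.1}. Letting $\lambda\to0$ in \eqref{tc.2}, we see that the infimum of $\|df\|^2$ in $\cE_\infty$, for a given boundary value $y$, is $\langle L_0y,y\rangle$. Hence
\[
\|\pa_qv\|^2=\inf\big\{\|du\|^2+\|L_0^{1/2}(\bv u-v)\|^2\ :\ u\in\dom d_{\cC_\infty}\big\}.
\]
Write $u$ as a closed form plus $d^{-1}w$. As the closed form varies, the projection of its boundary value to $\cH^q_-$ runs through $U^q$. So the infimum is the minimum of $\|w\|^2+\|y\|^2$ over exact forms $w$ and vectors $y\in\cH^q_-$, subject to
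\[
p\big(\pr_-\bv d^{-1}w+(2|W|)^{-1/2}y\big)=pv .
\]
The linear map of $(w,y)$ on the left, composed with its adjoint, is $p\cN p$ by \eqref{kr.3}. Therefore $\|\pa_qv\|^2=\langle(p\cN p)^{-1}pv,pv\rangle$. This shows that
\begin{equation}\label{kr.13}
\ker\pa_q=U^q,\qquad\det(p\cN p)=({\det}'\pa_q)^{-2}.
\end{equation}

It remains to collect the constants in \eqref{kr.11}. The constant term of $(q+1)\log(z_a+a)-\frac12\log z_a$ is
\[
(q+1)\sign(a)\log(2|a|)-\tfrac12\log|a|\quad\text{if }a\neq0,
\]
and it is $0$ if $a=0$. For $a<0$, \eqref{kr.12} adds $\log(2|a|)$. So each dimension of $\cH^q_a$ with $a\neq0$ contributes
\[
(-1)^q\big((q+\tfrac12)\sign(a)\log(2|a|)+\tfrac12\log2\big).
\]
By \eqref{cb.6}, these contributions add up to $2\alpha$.
\end{proof}

\section{Cusp degeneration of analytic torsion}\label{dg.0}

For $R<\infty$, the function $\theta_{\cC_R}=\theta_{X_R}-\theta_{\cE_R}-\Xi_R$ is regular. We now determine its limit.

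\begin{proposition}\label{dg.1}
The function $\theta_{\cC_\infty}$ is well defined and regular. As $R\to\infty$,
\[
\cI(\theta_{\cC_R})=\cI(\theta_{\cC_\infty})+\tfrac12\cI(\theta_{Z,R^*})-2\beta+o(1).
\]
\end{proposition}

\begin{proof}
We begin with $\cM_R$. By \eqref{cb.2}, its $\cV'$-sector is a sum over $a$ of tensor products. The first factor is the de Rham complex of $[0,R]$ with the measure $e^{-2a\phi_R}dr$, and the second is $\cV'_a$. Since $\cV'_a$ is acyclic, the supertrace of its heat operator vanishes. So the density in $r$ of this summand is $\theta_a(t)$ times the density of the supertrace of the heat operator of the interval. The latter integrates to $1$ if $R<\infty$, and to \eqref{tc.9} if $R=\infty$.

The $\cV^\perp$-sector is controlled by Proposition~\ref{hk.3}. In particular, the sum defining $\theta_{\cM_\infty}$ converges. By Lemma~\ref{tc.5}, so does the sum defining $\theta_{\cC_\infty}$.

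Now apply Lemma~\ref{tc.5} to each $J$. For $j\ge R/2$, compare $\cC_R$ with $\cM_R$ and $\cC_\infty$ with $\cM_\infty$. For $j<R/2$, compare $\cC_R$ with $\cC_\infty$ and $\cM_R$ with $\cM_\infty$. This gives
\[
\theta_{\cC_R}-\theta_{\cC_\infty}=\theta_{\cM_R}-\theta_{\cM_\infty}+O\big(\sqrt t\,e^{-cR^2/t}\big).
\]
In the $\cV^\perp$-sector of the right side, the terms with $j<R/2$ cancel up to the same error. To the terms with $j\ge R/2$ we apply Proposition~\ref{hk.3}. We obtain
\begin{equation}\label{dg.2}
\theta_{\cC_R}-\theta_{\cC_\infty}=\frac12\theta^\perp_{Z,R^*}+\frac12\sum_a\big(1-\erf(a\sqrt t\,)\big)\theta_a+e_R,
\end{equation}
where
\[
\|e_R\|_*\le Ce^{-cR},\qquad|e_R(t)|\le Ce^{-cR}\quad\text{for }1\le t\le R .
\]
The first two terms on the right of \eqref{dg.2} are regular. They are $O(e^{-ct})$ for $t\geq1$, uniformly in $R$. In particular $\theta_{\cC_\infty}$ has the required expansion at $t=0$.

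Put $c_\infty=\sum_q(-1)^qq\dim H^q(\bX;E)$. Proposition~\ref{tc.3} and Lemma~\ref{tc.5}(1) give
\[
|\theta_{\cC_R}(t)-c_\infty|\le CRe^{-ct}\qquad(t\ge1).
\]
Taking $R=\lceil t\rceil$ in \eqref{dg.2}, we get $\theta_{\cC_\infty}(t)=c_\infty+O(e^{-ct})$. So $\theta_{\cC_\infty}$ is regular. Returning to \eqref{dg.2}, we also get $|e_R(t)|\le CRe^{-ct}$ for $t\ge R$. Hence $\cI(e_R)\to0$, by \eqref{tc.6}.

Finally, $\theta_{Z,R^*}$ differs from $\theta^\perp_{Z,R^*}+\sum_a\theta_a$ by a constant. The result follows by applying $\cI$ to \eqref{dg.2}.
\end{proof}

\section{The comparison of the two torsions}\label{cm.0}

We use the Cheeger--M\"uller theorem in the following form. It is due to Bismut and Zhang \cite{BZ} for closed manifolds, and to Br\"uning and Ma \cite{BM} for manifolds with boundary. It also fixes our normalization of $\tau$, which is that of \cite{MR1}.

\begin{theorem}[\cite{BZ,BM}]\label{cm.1}
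Let $Y$ be a compact Riemannian manifold, and let $E\to Y$ be a flat bundle with a Hermitian metric inducing a flat metric on $\det E$. Suppose that both metrics are products near $\pa Y$ and that $\chi(\pa Y)=0$. With absolute boundary conditions, and for any basis $\mu$ of $H^*(Y;E)$,
\[
2\log\tau(Y,E,\mu)=\cI(\theta_Y)-\sum_q(-1)^q\log\Gram_Y(\mu^q).
\]
\end{theorem}

Theorem~\ref{int.2} is a special case of the next statement.

\begin{theorem}\label{cm.2}
Let $G$ and $\Gamma$ be as in \textup{(A)}, or let $\Gamma$ be a torsion free arithmetic subgroup of a group $\mathbf G$ as in \textup{(B)} which satisfies Assumption~\ref{cb.1}. Then $\theta_X$ is well defined and regular, and \eqref{int.3} holds.
\end{theorem}

\begin{proof}
The function $\theta_X=\theta_{\cC_\infty}+\theta_{\cE_\infty}+\Xi_\infty$ is regular by Proposition~\ref{dg.1}, \eqref{tc.10} and Proposition~\ref{kr.4}.

Apply Theorem~\ref{cm.1} to $Z$ at level $\phi$. By \eqref{cb.2},
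\begin{equation}\label{cm.3}
\tfrac12\cI(\theta_{Z,\phi})=\log\tau(Z,E,\mu_Z)-\phi\Str(W|_\cH).
\end{equation}
Apply it next to $X_R$, and use Proposition~\ref{kr.9}:
\[
2\log\tau(\bX,E,\mu_X)=\cI(\theta_{\cC_R})-\sum_q(-1)^q\log\Gram_{\cC_R}(\mu^q_X)+R^*\Str(W|_\cH).
\]
Insert Proposition~\ref{dg.1} and \eqref{cm.3}. The terms in $R^*$ cancel, and the Gram determinants converge by Proposition~\ref{tc.3}(3). In the limit we get
\[
2\log\tau(\bX,E,\mu_X)=\cI(\theta_{\cC_\infty})-\sum_q(-1)^q\log\Gram_{\cC_\infty}(\mu^q_X)+\log\tau(Z,E,\mu_Z)-2\beta .
\]
Together with Proposition~\ref{kr.10}, this is \eqref{int.3}.

We still have to remove the normalization of $r$ made in \S\ref{cb.0}. Replace $r$ by $r-u$ on one end, and let supertraces refer to the part of $\cH$ belonging to that end. The density of $\theta_X$ along the end tends to that of the $\cH$-sector, which is $-\Str(e^{-tW^2})/\sqrt{4\pi t}$. So $\theta_X$ increases by $u$ times this function. Since $\cI(e^{-ta^2}/\sqrt{4\pi t})=-|a|$, the left side of \eqref{int.3} increases by $\frac u2\Str|W|$.

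On the right side, $\alpha$ and $\beta$ do not change, and the norm of $\cH_a$ is multiplied by $e^{-au}$. The term $-\frac12\log\tau(Z,E,\mu_Z)$ increases by $\frac u2\Str W$. Because $\ker\pa_q=U^q$, the quantity
\[
\log\tau(\bX,E,\mu_X)-\sum_q(-1)^q\log{\det}'\pa_q
\]
depends on the inner product of $\cH^q_-$ only through its volume element. It increases by $-u\Str(W\pr_-)$. The total increase is again $\frac u2\Str|W|$.
\end{proof}

In most cases, the torsion of the boundary can be expressed through $\cV$ alone.

\begin{corollary}\label{cm.4}
Suppose that $\dim\fn^m\ge2$ for all $m$ as in Assumption~\ref{cb.1}. This holds, for instance, in case \textup{(B)} with $d>2$. Then
\[
\log\tau(Z,E,\mu_Z)=\frac12\sum_a\cI(\theta_a).
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{hk.3}, the left side of \eqref{cm.3} tends to $\frac12\sum_a\cI(\theta_a)$ as $\phi\to\infty$. So the coefficient of $\phi$ on the right side vanishes, and the formula follows.
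\end{proof}

\section{Examples: real hyperbolic manifolds}\label{ex.0}

In case (A), $\cV$ is the sum over the cusps of the spaces $(\Lambda\fn^*\otimes V_\varrho\otimes V_\sigma)^{\Gamma_P}$. Here $\Gamma_P$ acts on the first two factors through its finite image in $M$. We have $\theta_a(t)=\sum_{q,b}(-1)^{q+1}\dim V_{q,a,b}\,e^{-tb^2}$. So \eqref{tc.8} gives
\begin{equation}\label{ex.1}
\beta=-\frac12\sum_{q,a,b}(-1)^q\dim V_{q,a,b}\log\frac{a+\sqrt{a^2+b^2}}{b}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{int.4}]
Each $\Ad m$ is a rotation of the even dimensional space $\fn$. Its fixed space is therefore even dimensional, and we saw that it is nonzero. Corollary~\ref{cm.4} applies and gives
\[
\log\tau(Z,E,\mu_Z)=\sum_{q,a,b}(-1)^q\dim V_{q,a,b}\log b .
\]
Insert this and \eqref{ex.1} into \eqref{int.3}.
\end{proof}

Let $d=2n+1$, and let $\varrho$ be irreducible with highest weight $(k_1,\dots,k_{n+1})$. By Kostant's theorem \cite{Ko}, the weight of $\cH^q$ is $k_{q+1}+n-q$ for $q<n$, and the opposite number in degree $2n-q$. The weights in degree $n$ are $\pm k_{n+1}$. So the weight $0$ can occur only when $\varrho\cong\varrho\circ\vartheta$.

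Under the hypotheses of \cite{MR1}, there are no $L^2$-harmonic forms \cite{Pf}. Then $\mu_X=\mu_-$, which is the basis used in \cite{MR1}. In the notation of that paper, $\alpha=-\frac12\kappa^\varrho_\Gamma\alpha_\varrho$ and $\beta=-\frac12\kappa_\Gamma^\varrho\beta_\varrho$, so we recover its formula.

Now let $X$ be an oriented hyperbolic $3$-manifold with $\kappa$ cusps, and let $E=\bbC$. Then $\cV=\cH$. In degrees $0$, $1$, $2$, the weights are $1$, $0$, $-1$ and the dimensions are $\kappa$, $2\kappa$, $\kappa$. Hence
\[
\alpha=\frac\kappa4(1+2-5)\log2=-\frac\kappa2\log2 .
\]
The only nonzero connecting map is $\pa_2$. It sends $v$ to $\big(\int_Zv\big)/\vol(X)$ times the volume form. With $\vol(Z)$ the area at level $0$, its nonzero singular value is $\sqrt{\vol(Z)/\vol(X)}$. Corollary~\ref{int.4} becomes
\begin{equation}\label{ex.2}
T(X;\bbC)=2^{-\kappa/2}\sqrt{\frac{\vol(X)}{\vol(Z)}}\;\tau(\bX,\bbC,\mu_X).
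\end{equation}

\begin{proof}[Proof of Corollary~\ref{int.5}]
The manifold $\bX$ has the integral cohomology of a circle. So its Reidemeister torsion with respect to integral generators is $1$. The generator of $H^0$ has norm $\sqrt{\vol(X)}$. The generator of $H^1$ restricts to the parallel form on $Z$ with period $0$ on the longitude and $1$ on the meridian. This form has $L^2$-norm $L/\sqrt{\vol(Z)}$. Therefore
\[
\tau(\bX,\bbC,\mu_X)=\frac{\sqrt{\vol(X)\vol(Z)}}{L},
\]
and the result follows from \eqref{ex.2}.
\end{proof}

\end{document}
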